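\documentclass[11pt]{amsart}

\usepackage{amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\opH}{H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Syz}{Syz}
\newcommand{\Hbul}{\opH^\bullet}
\newcommand{\Hev}{\opH^{\textup{ev}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\G}{\mathbb{G}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Degree bounds for cohomology rings]{Degree bounds for the cohomology rings of restricted Lie superalgebras and finite supergroup schemes}
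\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective form of cohomological finite generation for finite group schemes and finite supergroup schemes over a field of characteristic $p>0$: if $G$ has order $n$, then its cohomology ring is generated in degrees at most $2^{11n(\log_2 n)^4}$. We also show that an exponential bound is unavoidable. For every $p$ there exist $\gamma>0$ and finite group schemes of arbitrarily large order $n$, arising from nilpotent restricted Lie algebras, whose cohomology rings need a generator of degree at least $2^{n^\gamma}$. In particular, Benson's regularity conjecture and Symonds's degree bound, which are theorems for finite groups, fail for finite group schemes in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The theory of support varieties rests on the finite generation of cohomology rings. Finite generation was proved for finite groups by Venkov \cite{Ven} and Evens \cite{Eve}, for restricted Lie algebras by Friedlander and Parshall \cite{FP}, and for all finite group schemes by Friedlander and Suslin \cite{FS}. Drupieski \cite{Dru1} proved it for restricted Lie superalgebras and reduced the case of finite supergroup schemes to the existence of universal classes for $GL(m|n)$, which he went on to construct in \cite{Dru2}. There are further extensions to reductive groups \cite{TvdK} and to noetherian base rings \cite{vdK}. These theorems are qualitative. The proofs produce a subalgebra over which the cohomology ring is finite, but they do not say where the last generator lies. Anyone who wants the explicit structure of these rings, one of the aims set out in \cite{Dru1}, needs to know how far a calculation must be carried.

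For finite groups the answer is known, and it is very clean. Benson \cite{Ben} conjectured that the cohomology ring of a finite group has Castelnuovo--Mumford regularity zero. Symonds \cite{Sym} proved this, and deduced that the cohomology ring of a nontrivial group $G$ is generated in degrees at most $|G|-1$. His proof uses actions of $G$ on manifolds, so it does not apply to group schemes. Even so, one might expect the same statements to hold for them, since the duality that lies behind Benson's conjecture does extend to finite group schemes \cite{BIKP1}. We know of no explicit bound in the literature that applies to all finite group schemes, and of no earlier counterexample to the extension of Symonds's theorem.

In this paper we show that group schemes behave quite differently from groups, and we find the true order of growth. Fix a field $k$ of characteristic $p>0$. Let $B_k(n)$ be the least integer such that the cohomology ring of every finite $k$-group scheme of order at most $n$ is generated in degrees at most $B_k(n)$. We prove that there exists $\gamma>0$, depending only on $p$, such that
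\[
2^{n^{\gamma}/2}\ \leq\ B_k(n)\ \leq\ 2^{11n(\log_2 n)^4}
\]
for all large $n$, and that the same is true for finite supergroup schemes (Corollary \ref{cor:growth}). Thus $\log\log B_k(n)$ has the same order of magnitude as $\log n$, whereas for finite groups the corresponding function is less than $n$. The lower bound is attained by nilpotent restricted Lie algebras, and the regularity of their cohomology rings is doubly exponential in a constant multiple of their dimension (Theorem \ref{thm:lower}). The upper bound comes with bounds for the relations and for cohomology with coefficients (Theorem \ref{thm:upper}). It also locates the source of the growth: when the Krull dimension of the cohomology ring is bounded, the bound is quasi-polynomial in $n$.

Two limitations should be stated. We do not determine the best exponent of $n$, which our results place between $\gamma$ and $1$. Also, the upper bound uses the known finite generation theorems, so it gives no new case of the conjecture of Etingof and Ostrik \cite{EO} that finite generation holds in every finite tensor category.

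The paper is organized as follows. Section \ref{sec:prelim} fixes notation and recalls two results from commutative algebra: Hermann's doubly exponential upper bound for syzygies \cite{Her}, and the examples of Mayr and Meyer \cite{MM} and of Bayer and Stillman \cite{BS} that show such growth to occur. In Section \ref{sec:lower} we carry these examples into the cohomology of restricted Lie superalgebras. A matrix of linear forms defines a module $M$ over an abelian restricted Lie superalgebra $\fa$, and the kernel of the matrix appears in the cohomology of $\fa\ltimes M^*$. When $\fa$ is purely odd, or when $p=2$, the module comes from the Bernstein--Gelfand--Gelfand correspondence \cite{BGG}.

The main difficulty lies with ordinary Lie algebras in odd characteristic. There the polynomial generators of the cohomology of $\fa$ have degree two, and the usual way of realizing a matrix in them, by means of syzygies of the trivial module, gives a module of dimension exponential in $\dim\fa$. That would cancel one of the two exponentials. In Section \ref{subsec:odd} we construct instead a module whose dimension is linear in the size of the matrix.

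In Section \ref{sec:multiple} we use the multiple complexes of Benson and Carlson \cite{BC} to express cohomology through a single matrix over a polynomial ring. Finally, in Section \ref{sec:upper} we estimate the size of this matrix for an arbitrary finite supergroup scheme and deduce the upper bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

Throughout, $k$ is a field of characteristic $p>0$. We follow the conventions of \cite{Dru1} for superalgebras and supergroup schemes. The case $p=2$ is allowed, with the understanding that all objects are then purely even. Modules over supergroup schemes and Lie superalgebras are finite-dimensional supermodules, and cohomology groups include both parities.

Let $G$ be a finite supergroup scheme. Its \emph{order} is $|G|=\dim_k k[G]$, and its group algebra is $kG=k[G]^*$. The algebra $kG$ is self-injective, and the tensor product of a projective module with any module is projective. The ring $\Hbul(G,k)$ is graded-commutative in the super sense \cite[Remark 3.2.2]{Dru1}, so
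\[
R(G)=\Hev(G,k)_{\ol 0}
\]
is an ordinary commutative ring. By \cite{FS} and \cite[Theorem 5.5.1]{Dru2}, $R(G)$ is finitely generated, and $\Hbul(G,M)$ is a finite $R(G)$-module for each $M$. Write $r(G)$ for the Krull dimension of $R(G)$.

Let $R$ be a nonnegatively graded algebra with $R^0=k$, and let $R^+$ be the ideal of elements of positive degree. We write $\beta(R)$ for the least $d\geq0$ such that $R$ is generated in degrees at most $d$, and we set $\beta(G)=\beta(\Hbul(G,k))$. A graded $R$-module $X$ \emph{has a minimal generator in degree $d$} if $X/XR^+$ is nonzero in degree $d$. All of these notions are unaffected by extension of the field $k$.

Given a finite-dimensional restricted Lie superalgebra $L$, write $V(L)$ for its restricted enveloping superalgebra. This is the group algebra of an infinitesimal supergroup scheme of order $p^{\dim L_{\ol0}}\,2^{\dim L_{\ol1}}$; see \cite[\S4.4]{Dru1}. The notation $\Hbul(L,k)$ refers to the cohomology of the unrestricted enveloping superalgebra.

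\subsection{Syzygies}

The first result we need is due to Hermann \cite{Her}. We quote it in the form given in \cite[Theorem 3.2]{Asc}.

\begin{theorem}\label{thm:Hermann}
Let $\Theta$ be a matrix over $k[t_1,\ldots,t_r]$ with at most $\rho$ rows and with entries of degree at most $e$, where $\rho,e\geq1$. Then $\ker\Theta$ is generated by vectors whose entries have degree at most $(2\rho e)^{2^r}$.
\end{theorem}

Given homogeneous elements $f_1,f_2,\ldots$ of a polynomial ring $S$, write $\Syz(f)$ for the module of tuples $(v_j)$ in $S$ with $\sum_j v_jf_j=0$. A tuple has degree $d$ if each $v_j$ is homogeneous of degree $d-\deg f_j$. The next result is due to Bayer and Stillman \cite{BS}, who derived it from the construction of Mayr and Meyer \cite{MM}.

\begin{theorem}\label{thm:MM}
There is an absolute constant $c_0$ with the following property. For each field $k$ and each $m\geq1$, there exist at most $c_0m$ homogeneous polynomials $f_j$ in at most $c_0m$ variables over $k$ such that:
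\begin{enumerate}
\item each $f_j$ is a monomial or a difference of two monomials, and $1\leq\deg f_j\leq c_0$;
\item $\Syz(f)$ has a minimal generator in some degree $d\geq 2^{2^m}$.
\end{enumerate}
\end{theorem}

Let $\Theta=\sum_{i=1}^n x_i\Theta_i$ be a $b\times a$ matrix of linear forms over $S=k[x_1,\ldots,x_n]$. We call $n+a+b$ the \emph{size} of $\Theta$, and we call $\Theta$ \emph{sparse} if each column involves at most two of the variables. The module $\ker\Theta\subset S^a$ is graded by the degree of the entries of a vector.

\begin{lemma}\label{lem:linear}
There is an absolute constant $c_1$ such that, for each $m\geq1$, there exists a sparse matrix of linear forms over $k$, in at least two variables and of size at most $c_1m$, whose kernel has a minimal generator in some degree $d\geq2^{2^m}$.
\end{lemma}

\begin{proof}
Let $f_j\in S_0$ be the polynomials of Theorem \ref{thm:MM}, set $\delta_j=\deg f_j$, and let $S=S_0[z]$ for a new variable $z$. Write each term $\tau$ of $f_j$ as $\epsilon_\tau x_{\tau,1}\cdots x_{\tau,\delta_j}$, where $\epsilon_\tau=\pm1$ and the $x_{\tau,l}$ are variables of $S_0$. Introduce an unknown $u_j$ for each $j$, and unknowns $w_{\tau,1},\ldots,w_{\tau,\delta_j}$ for each term $\tau$ of $f_j$. Put $w_{\tau,0}=u_j$, and consider the linear system
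\[
z\,w_{\tau,l}-x_{\tau,l}\,w_{\tau,l-1}=0\quad(1\leq l\leq\delta_j),\qquad
\sum_j\sum_{\tau\text{ in }f_j}\epsilon_\tau\, z\,w_{\tau,\delta_j}=0 .
\]
Its matrix $\Theta$ has linear entries, and its size is bounded by a constant multiple of $m$. The column of $u_j$ involves only the variables $x_{\tau,1}$ for the at most two terms $\tau$ of $f_j$. The column of $w_{\tau,l}$ involves only $z$ and, if $l<\delta_j$, the variable $x_{\tau,l+1}$. So $\Theta$ is sparse.

The first group of equations gives $z^{\delta_j}w_{\tau,\delta_j}=x_{\tau,1}\cdots x_{\tau,\delta_j}u_j$, so that $z^{\delta_j}$ divides $u_j$. Hence the solutions in $S$ of this group are exactly
\[
u_j=z^{\delta_j}v_j,\qquad w_{\tau,l}=z^{\delta_j-l}x_{\tau,1}\cdots x_{\tau,l}\,v_j\qquad(v_j\in S).
\]
The last equation then says that $\sum_j f_jv_j=0$. Therefore $\ker\Theta\cong\Syz(f)\otimes_{S_0}S$ as graded $S$-modules, and this module has minimal generators in the same degrees as $\Syz(f)$.
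\end{proof}

\subsection{Regularity}\label{subsec:reg}

Let $R$ be a finitely generated graded-commutative algebra with $R^0=k$, and set $\fm=R^+$. The \emph{regularity} of $R$ is defined in terms of local cohomology by
\[
\reg R=\max\{\,i+j:\opH^i_{\fm}(R)^j\neq0\,\}.
\]
If $R$ is finite over a polynomial subalgebra with generators in degrees $d_1,\ldots,d_r$, then by \cite[Proposition 2.1]{Sym},
\begin{equation}\label{eq:reg}
\beta(R)\leq\max\Big\{d_1,\ldots,d_r,\ \reg R+\sum_{i=1}^r(d_i-1)\Big\}.
\end{equation}

\section{Lower bounds for restricted Lie superalgebras}\label{sec:lower}

\subsection{Semidirect products}

Let $\fa$ be a finite-dimensional restricted Lie superalgebra, and let $M$ be a $V(\fa)$-module. Regard $M^*$ as an abelian Lie superalgebra with trivial restriction map, and form the semidirect product $L=\fa\ltimes M^*$. Then $V(L)$ is the smash product of $V(M^*)$ and $V(\fa)$.

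\begin{lemma}\label{lem:semidirect}
If the $\Hbul(V(\fa),k)$-module $\Hbul(V(\fa),M)$ has a minimal generator in degree $d$, then $\beta(\Hbul(V(L),k))\geq d+1$. The same statement holds for unrestricted cohomology.
\end{lemma}

\begin{proof}
Grade $L$ by placing $\fa$ in weight $0$ and $M^*$ in weight $1$. Then $\Hbul(V(L),k)$ acquires a nonnegative weight grading, which is respected by products and by the Lyndon--Hochschild--Serre (LHS) spectral sequence
\[
E_2^{i,j}=\opH^i(V(\fa),\opH^j(V(M^*),k))\Rightarrow\opH^{i+j}(V(L),k).
\]
The normalized cobar complex shows that $\opH^j(V(M^*),k)$ is concentrated in weights at least $j$. It also shows that the weight $0$ part of $\Hbul(V(M^*),k)$ is $k$, in degree $0$, and that the weight $1$ part is $M$, in degree $1$. In each of these two weights the spectral sequence therefore has a single row. Thus inflation identifies $\Hbul(V(\fa),k)$ with the weight $0$ part of $\Hbul(V(L),k)$, and the weight $1$ part is isomorphic as a module over it, up to signs, to $\opH^{\bullet-1}(V(\fa),M)$.

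A product of homogeneous classes has weight $1$ only if one factor has weight $0$ and the other has weight $1$. So the given minimal generator determines an indecomposable class in $\opH^{d+1}(V(L),k)$. The unrestricted case is proved in the same way.
\end{proof}

\subsection{Modules over exterior algebras}

In this subsection, $\fa$ is the abelian restricted Lie superalgebra with basis $z_1,\ldots,z_n$, where the $z_i$ are odd if $p>2$, and are even with $z_i^{[2]}=0$ if $p=2$. In both cases $V(\fa)$ is an exterior algebra, and $\Hbul(V(\fa),k)$ is the polynomial ring $S=k[x_1,\ldots,x_n]$ with generators in degree $1$. The following is the simplest case of the correspondence of \cite{BGG}.

\begin{proposition}\label{prop:exterior}
Let $\Theta$ be a $b\times a$ matrix of linear forms over $S$. There is a $V(\fa)$-module $M$ of dimension $a+b$, annihilated by all products $z_iz_j$, such that $\Hbul(V(\fa),M)\cong\ker\Theta\oplus\coker\Theta$ as graded $S$-modules.
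\end{proposition}

\begin{proof}
Take $M=k^a\oplus k^b$, with the second summand odd if $p>2$. Let $z_i$ act by $\Theta_i:k^a\to k^b$ on the first summand and by zero on the second. By the Koszul resolution of $k$, the cohomology is computed by the complex of $S$-modules $M\otimes S$ with differential $\sum_i z_i\otimes x_i$, up to signs that can be absorbed by rescaling. This differential is $\Theta:S^a\to S^b$ on the first summand and is zero on the second.
\end{proof}

\subsection{Modules over truncated polynomial algebras}\label{subsec:odd}

Now assume that $p>2$. Let $\fa$ be the purely even abelian Lie algebra with basis $z_1,\ldots,z_n$ and trivial restriction map, so that $V(\fa)=k[z_1,\ldots,z_n]/(z_1^p,\ldots,z_n^p)$. Let $\Lambda$ be the exterior algebra on generators $\lambda_1,\ldots,\lambda_n$ of cohomological degree $1$, and let $S$ be the polynomial algebra on generators $x_1,\ldots,x_n$ of cohomological degree $2$. The tensor product of the periodic resolutions for the factors $k[z_i]/(z_i^p)$ shows that $\Hbul(V(\fa),M)$ is the cohomology of $M\otimes\Lambda\otimes S$ with differential
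\begin{equation}\label{eq:small}
\partial=\sum_{i=1}^n\Big(z_i\otimes\lambda_i\otimes1+z_i^{p-1}\otimes\frac{\partial}{\partial\lambda_i}\otimes x_i\Big).
\end{equation}
In particular, $\Hbul(V(\fa),k)=\Lambda\otimes S$. Multiplication by $x_i$ on the complex is the periodicity operator of the $i$-th factor, so it induces the cup product with $x_i\in\opH^2(V(\fa),k)$.

\begin{proposition}\label{prop:truncated}
Let $\Theta$ be a sparse $b\times a$ matrix of linear forms in $n\geq2$ variables. There is a $V(\fa)$-module $M$ of dimension $(2p-1)a+b$ with the following property. If $\ker\Theta$ has a minimal generator in degree $d$, then the $\Hbul(V(\fa),k)$-module $\Hbul(V(\fa),M)$ has a minimal generator in degree $2d+1$.
\end{proposition}

\begin{proof}
For each column $c$, choose a set $I_c$ of exactly two indices that includes the indices of the variables occurring in that column. Let $M=M_1\oplus\cdots\oplus M_p$ be the graded space with basis
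\[
e_{c,i}^{\,j}\in M_j\quad(1\leq c\leq a,\ i\in I_c,\ 1\leq j\leq p-1),\qquad e_c\in M_2\quad(1\leq c\leq a),
\]
together with $y_1,\ldots,y_b\in M_p$. Define operators $z_i$ of degree $1$ by
\begin{align*}
z_i\,e_{c,i}^{\,j}&=e_{c,i}^{\,j+1} &&\text{if }j<p-1,\\
z_i\,e_{c,i}^{\,p-1}&=\textstyle\sum_{s=1}^b(\Theta_i)_{sc}\,y_s,\\
z_i\,e_{c,i'}^{\,1}&=e_c &&\text{if }I_c=\{i,i'\},
\end{align*}
and let $z_i$ annihilate all remaining basis vectors. The image of $z_l$ lies in the span of the $y_s$, the $e_c$, and the $e_{c,l}^{\,j}$ with $j\geq2$. Each of these is killed by $z_i$ if $i\neq l$. Hence $z_iz_l=0$ for $i\neq l$. Also $z_i^p=0$ for degree reasons. So $M$ is a graded $V(\fa)$-module, where $\deg z_i=1$.

The grading induces a weight grading on cohomology that is compatible with cup products. On the complex \eqref{eq:small}, $\lambda_i$ has weight $1$, $x_i$ has weight $p$, and $M_j$ has weight $-j$. Define the \emph{defect} of an element of cohomological degree $q$ and weight $w$ to be $pq-2w$. Defects add under cup products, and $\partial$ raises the defect by $p$. The summand $\Lambda^t\otimes S$ of $\Hbul(V(\fa),k)$ has defect $(p-2)t$, and
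\begin{equation}\label{eq:defect}
M_j\otimes\Lambda^t\otimes S\quad\text{has defect}\quad(p-2)t+2j .
\end{equation}

Let $X$ be the part of $\Hbul(V(\fa),M)$ of defect $p$. We claim that $X\cong\ker\Theta$ as $S$-modules. Since $p$ is odd and $j\geq1$, the equation $(p-2)t+2j=p$ forces $t=j=1$. There are no cochains of defect $0$. So $X$ is the module of cocycles in $M_1\otimes\Lambda^1\otimes S$. Write an element of this space as $\sum_l m_l\lambda_l$, where
\[
m_l=\sum_{c}\sum_{i\in I_c}s_{c,i,l}\,e_{c,i}^{\,1},\qquad s_{c,i,l}\in S.
\]
By \eqref{eq:small}, it is a cocycle if and only if
\begin{equation}\label{eq:cocycle}
z_im_l=z_lm_i\quad\text{for all }i\neq l,\qquad\text{and}\qquad\sum_l x_l\,z_l^{p-1}m_l=0 .
\end{equation}
Let $i\in I_c$ and $l\neq i$. Comparing the coefficients of $e_{c,i}^{\,2}$ in $z_im_l$ and $z_lm_i$ gives $s_{c,i,l}=0$. If $I_c=\{i,i'\}$, then comparing the coefficients of $e_c$ in $z_im_{i'}$ and $z_{i'}m_i$ gives $s_{c,i',i'}=s_{c,i,i}$. Thus the first condition in \eqref{eq:cocycle} implies that
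\[
m_l=\sum_{c\,:\,l\in I_c}s_c\,e_{c,l}^{\,1}
\]
for a unique vector $s=(s_c)\in S^a$. Conversely, elements of this form satisfy the first condition, since $z_im_l=\sum_{c\,:\,I_c=\{i,l\}}s_ce_c$ is symmetric in $i$ and $l$. For such elements the second condition in \eqref{eq:cocycle} reads $\Theta s=0$. This proves the claim. A vector $s$ with entries of polynomial degree $d$ corresponds to a class of cohomological degree $2d+1$.

It remains to see that the only decomposable classes in $X$ are those in $XS^+$. Suppose that a class in $\Hbul(V(\fa),M)$ is multiplied by a class in $\Lambda^t\otimes S$ with $t\geq1$, and that the product has defect $p$. Then the first class has defect $p-(p-2)t\leq2$. By \eqref{eq:defect}, it is represented by a cocycle in $M_1\otimes\Lambda^0\otimes S$. But $\partial$ is injective on this space, because the coefficient of $e_{c,i}^{\,2}\lambda_i$ in $\partial(m)$ is the coefficient of $e_{c,i}^{\,1}$ in $m$. So the class is zero. Hence every minimal generator of $X$ over $S$ is a minimal generator of $\Hbul(V(\fa),M)$ over $\Hbul(V(\fa),k)$.
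\end{proof}

\subsection{Generators of large degree}

Set $c_2=2c_1$, where $c_1$ is the constant of Lemma \ref{lem:linear}.

\begin{theorem}\label{thm:lower}
Let $k$ be a field of characteristic $p>0$, and let $m\geq1$.
\begin{enumerate}
\item There is a nilpotent restricted Lie algebra $L$ over $k$, of dimension at most $c_2pm$, such that
\[
\beta(\Hbul(V(L),k))\geq2^{2^m}\qquad\text{and}\qquad\reg\Hbul(V(L),k)\geq2^{2^m}-\dim L .
\]
\item If $p>2$, there is a two-step nilpotent restricted Lie superalgebra $L$ over $k$, of dimension at most $c_2m$, such that each of $\Hbul(V(L),k)$ and $\Hbul(L,k)$ needs a generator of degree at least $2^{2^m}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Theta$ be the matrix of Lemma \ref{lem:linear}. For (2), and for (1) when $p=2$, take $\fa$ and $M$ from Proposition \ref{prop:exterior}. For (1) when $p>2$, take them from Proposition \ref{prop:truncated}. Set $L=\fa\ltimes M^*$. Its dimension is $n+a+b$ in the first case and $n+(2p-1)a+b$ in the second, so it satisfies the stated bounds. It is nilpotent because $\fa$ is abelian and acts nilpotently on $M$, and it is two-step nilpotent in the first case. The assertions about generators now follow from Lemma \ref{lem:semidirect}. For the unrestricted statement in (2), note that the restricted and unrestricted enveloping superalgebras of the purely odd superalgebra $\fa$ coincide.

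To estimate the regularity in (1), we may assume that $k$ is algebraically closed. By \cite{FP} (see also \cite[Theorem 1.5]{FS}), $\Hbul(V(L),k)$ is finite over a subalgebra generated by $\dim L$ classes of degree $2$. By Noether normalization, it is then finite over a polynomial subalgebra on at most $\dim L$ classes of degree $2$. Since $2^{2^m}>2$, the estimate follows from \eqref{eq:reg}.
\end{proof}

\begin{remark}
The Lie algebras in (1) are algebraic. Indeed, any product of $p$ of the operators $z_i$ annihilates $M$, so the truncated exponential makes $M$ a rational module for $\G_a^n$. Then $V(L)$ is the group algebra of the first Frobenius kernel of the smooth unipotent group $\G_a^n\ltimes M^*$. So Benson's conjecture already fails for first Frobenius kernels of smooth unipotent groups.
\end{remark}

\begin{remark}
It is instructive to see why the argument does not contradict \cite{Sym}. In (1), the augmented algebra $V(\fa)$ is isomorphic to the group algebra of $E=(\Z/p)^n$. So $\Hbul(E,M)$ also needs a generator of degree at least $2^{2^m}$ as a module over $\Hbul(E,k)$. Taking $k=\Fp$, one can form the finite group $E\ltimes M^*$, of order at most $p^{c_2pm}$. What is missing for this group is the weight grading used in Lemma \ref{lem:semidirect}. The group algebra of $M^*$ is only filtered as a Hopf algebra, and nothing prevents the classes coming from $\Hbul(E,M)$ from being decomposable.
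\end{remark}

\section{Multiple complexes}\label{sec:multiple}

In this section $G$ is a finite supergroup scheme, $N\geq2$ is an even integer, and $r\geq1$. We assume given nonzero classes $\zeta_1,\ldots,\zeta_r\in\opH^N(G,k)_{\ol0}$ such that $\Hbul(G,M)$ is finite over $S=k[t_1,\ldots,t_r]$ for every $M$, where $t_i$ acts as $\zeta_i$. Let $P_\bullet$ be the minimal projective resolution of $k$, and set
\[
\kappa=\sum_{j=0}^{N-1}\dim P_j .
\]

\subsection{A finite model for cohomology}

The construction in the next proof is that of Benson and Carlson \cite{BC} for finite groups. We include it in order to keep track of its size.

\begin{proposition}\label{prop:model}
For each $M$, the $S$-module $\Hbul(G,M)$ is the cohomology of a differential graded $S$-module $F$ with the following properties. It is free on at most $\kappa^r\dim M$ generators, these lie in cohomological degrees between $0$ and $rN$, and the matrix of the differential has entries of polynomial degree at most $1$.
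\end{proposition}

\begin{proof}
The class $\zeta_i$ is represented by a surjection $\Omega^N(k)\to k$. Pushing out along it gives an exact sequence
\[
0\to k\to Y_i\to P_{N-2}\to\cdots\to P_0\to k\to0,
\]
in which $Y_i$ is a quotient of $P_{N-1}$. Let $C_i$ be the complex $Y_i\to P_{N-2}\to\cdots\to P_0$, in homological degrees $N-1,\ldots,0$. Its total dimension is at most $\kappa$. Splicing infinitely many copies of $C_i$ by the map $P_0\to k\to Y_i$ gives an exact resolution $Q_i$ of $k$. Moving each copy onto the preceding one defines a surjective chain map $t_i:Q_i\to Q_i$ of degree $-N$ with kernel $C_i$. In the derived category this map represents $\pm\zeta_i$, and we normalize the sign to be positive.

Set $C=C_1\otimes\cdots\otimes C_r$ and $Q=Q_1\otimes\cdots\otimes Q_r$. We claim that all terms of $C$ are projective. This is clear except for the top term $Y=Y_1\otimes\cdots\otimes Y_r$. Put $X_i=\Ext^\bullet_G(C_1\otimes\cdots\otimes C_i,M)$, with $X_0=\Hbul(G,M)$. The short exact sequence $0\to C_i\to Q_i\to Q_i\to0$ shows that, up to shifts, the $S$-module $X_i$ is an extension of the kernel of $t_i$ on $X_{i-1}$ by its cokernel. By induction, $X_i$ is a finite $S$-module on which $t_1,\ldots,t_i$ act nilpotently. So $X_r$ is finite-dimensional. Since the other terms of $C$ are projective, it follows that $\Ext_G^j(Y,M)=0$ for $j\gg0$. Taking $M=kG/\rad(kG)$ shows that $Y$ has finite projective dimension. Then $Y$ is projective, because $kG$ is self-injective.

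As a graded module, $Q$ is a direct sum of shifted copies of $C$, one for each monomial in $S$. By the K\"unneth formula it is therefore a projective resolution of $k$. Set $F=\Hom_G(Q,M)$. The maps $t_i$ act on separate tensor factors and have even degree and even parity, so they commute. They make $F$ a differential graded $S$-module that is free on $\Hom_G(C,M)$, and on cohomology $t_i$ acts as $\zeta_i$. The differential of $Q$ is the sum of the differential of $C$ and of $r$ splicing maps, each of which changes one index by one. Hence the differential of $F$ maps $\Hom_G(C,M)$ into $\Hom_G(C,M)+\sum_it_i\Hom_G(C,M)$. Finally, $\dim\Hom_G(C,M)\leq\kappa^r\dim M$, and $C$ lies in degrees between $0$ and $r(N-1)$.
\end{proof}

\subsection{Generators and relations}

\begin{theorem}\label{thm:abstract}
Keep the assumptions of this section.
\begin{enumerate}
\item For each $M\neq0$, the $S$-module $\Hbul(G,M)$ is generated in degrees at most $2N(2\kappa^r\dim M)^{2^r}$.
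\item The algebra $\Hbul(G,k)$ has a presentation with generators in degrees at most $2N(2\kappa^r)^{2^r}$ and relations in degrees at most $4N(2\kappa^r)^{2\cdot4^r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\rho=\kappa^r\dim M$ and $e=(2\rho)^{2^r}$. Let $\Theta$ be the matrix of the differential of the module $F$ in Proposition \ref{prop:model}. By Theorem \ref{thm:Hermann}, the cocycles in $F$ are generated by finitely many vectors $u_j$ with entries of polynomial degree at most $e$. Passing to homogeneous components, we may assume that the $u_j$ are homogeneous. Their cohomological degrees are at most $N(r+e)\leq2Ne$. This proves (1).

Now take $M=k$, and include a representative of the identity among the $u_j$. The algebra $\Hbul(G,k)$ is generated by the $\zeta_i$ and the classes $[u_j]$, all of degree at most $2Ne$. Let $U$ be the matrix with columns $u_j$. The $S$-linear relations among the $[u_j]$ are obtained by projection from the kernel of the block matrix $(U\mid\Theta)$. This matrix has at most $\rho$ rows and entries of degree at most $e$. By Theorem \ref{thm:Hermann}, its kernel is generated by homogeneous vectors with entries of degree at most
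\[
e'=(2\rho e)^{2^r}\leq(2\rho)^{2\cdot4^r}.
\]
So the $S$-linear relations are generated in cohomological degrees at most $Ne'+2Ne\leq3Ne'$. To obtain a presentation of the algebra, we add the relations identifying the identity, making the $\zeta_i$ central, and expressing each product $[u_j][u_l]$ as an $S$-linear combination of the generators. These have degrees at most $4Ne\leq4Ne'$.
\end{proof}

\section{Upper bounds for finite supergroup schemes}\label{sec:upper}

In this section $G$ is a nontrivial finite supergroup scheme, and we set
\[
\ell=\ell(G)=\log_2|G|\geq1 .
\]
Until Section \ref{subsec:main} we assume that $k$ is algebraically closed. Then $G=G^0\rtimes\pi$, with $G^0$ infinitesimal and $\pi$ a finite group; see \cite[Lemma 5.3.1]{Dru1}, or \cite[\S6.8]{Wat} in the purely even case. We need bounds for the three quantities $r$, $\kappa$, and $N$ of Section \ref{sec:multiple}.

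\subsection{The growth of cohomology}

\begin{lemma}\label{lem:growth}
For each $G$-module $M$ and each $j\geq0$,
\begin{equation}\label{eq:growth}
\sum_{i=0}^j\dim\opH^i(G,M)\leq(j+1)^{\ell(G)}\dim M .
\end{equation}
\end{lemma}

\begin{proof}
The function $\ell$ is additive on extensions. So the LHS spectral sequence shows that if \eqref{eq:growth} holds for all modules over a normal subgroup and over the corresponding quotient, then it holds for $G$. It therefore suffices to treat finite groups and infinitesimal supergroup schemes.

First suppose that $G$ is $\Z/p$, the first Frobenius kernel of $\G_a$, or the odd additive supergroup. Then $kG$ is local and each $\opH^i(G,k)$ is one-dimensional. So $\dim\opH^i(G,M)\leq\dim M$, and \eqref{eq:growth} holds. Every nontrivial unipotent finite supergroup scheme maps onto one of these three \cite[\S3]{BIKP2}; for ordinary group schemes this is classical. By induction, \eqref{eq:growth} holds for all unipotent $G$. It then holds for finite groups, because restriction to a Sylow $p$-subgroup is injective.

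Now let $G$ be infinitesimal, and filter $k[G]$ by the powers of its augmentation ideal. The associated graded algebra is a connected graded commutative Hopf superalgebra. It is thus the coordinate superalgebra of a unipotent supergroup scheme $U$ with $|U|=|G|$. The induced filtration of the Hochschild complex gives a spectral sequence from $M\otimes\Hbul(U,k)$ to $\Hbul(G,M)$, as in \cite[I.9.13]{Jan}. So \eqref{eq:growth} for $G$ follows from \eqref{eq:growth} for $U$.
\end{proof}

\begin{corollary}\label{cor:kappa}
One has $r(G)\leq\ell$. If $P_\bullet$ is the minimal projective resolution of $k$, then for each $N\geq1$,
\[
\sum_{j=0}^{N-1}\dim P_j\leq|G|^2N^\ell .
\]
\end{corollary}

\begin{proof}
The ring $R(G)$ contains a polynomial ring on $r(G)$ homogeneous generators, so the first statement follows from \eqref{eq:growth} with $M=k$. For the second, let $T=kG/\rad(kG)$. The number of indecomposable summands of $P_j$ is at most $\dim\Hom_G(P_j,T)=\dim\opH^j(G,T)$. Each summand has dimension at most $|G|$, and $\dim T\leq|G|$. Now apply \eqref{eq:growth} with $M=T$.
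\end{proof}

\subsection{Systems of parameters}

Call a set of homogeneous elements of positive degree in $R(G)$ \emph{sufficient} if $\Hbul(G,M)$ is finite, for every $M$, over the subalgebra that the set generates. Equivalently, the origin is the only common zero of the set in $\Spec R(G)$. Replacing the elements by positive powers does not affect this property.

\begin{proposition}\label{prop:parameters}
There is an even integer $N$ with $2\leq N\leq|G|^{\ell+4}$ such that $\opH^N(G,k)_{\ol0}$ contains a sufficient set of $r(G)$ elements.
\end{proposition}

\begin{proof}
We first find an even $N_0\leq2|G^0|$ such that $\opH^{N_0}(G^0,k)_{\ol0}$ is sufficient for $G^0$. Suppose that the underlying purely even subgroup of $G^0$ is trivial. Then $kG^0$ is an exterior algebra on odd primitive elements, and we can take $N_0=2$. Otherwise, let $h\geq1$ be the height of $G^0$. This is also the height of the even subgroup \cite[\S4.2]{Dru1}, whose coordinate algebra is a truncated polynomial algebra \cite[\S14.4]{Wat}. Hence $p^h\leq|G^0|$.

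The restrictions of the universal extension classes generate a subalgebra of $\Hbul(G^0,k)$ over which each $\Hbul(G^0,M)$ is finite. Its generators are even classes of degrees $2p^{i-1}$ for $1\leq i\leq h$ and, in the super case, odd classes of degree $p^h$. This is \cite[Theorem 1.5]{FS} for group schemes. For supergroup schemes it is shown in the proof of \cite[Theorem 5.4.2]{Dru1}, the required classes being supplied by \cite[Theorem 5.5.1]{Dru2}. Passing to powers, we can take $N_0=2p^h$.

Next we pass from $G^0$ to $G$. Let $v$ be a closed point of $\Spec R(G^0)$ other than the origin. Since $k$ is infinite, there is an $x\in\opH^{N_0}(G^0,k)_{\ol0}$ that vanishes at no point of the $\pi$-orbit of $v$. Then $\prod_{g\in\pi}g.x$ is invariant and does not vanish at $v$. So the $\pi$-invariants in $\opH^{N_0|\pi|}(G^0,k)_{\ol0}$ are sufficient for $G^0$. For each element $\xi$ of a basis of this space, the Evens norm gives a class $\eta\in R(G)$, of degree $N_0|\pi|^2$, whose restriction to $G^0$ is $\xi^{|\pi|}$. See \cite[Lemma 1.9]{FS} and the proof of \cite[Theorem 5.3.3]{Dru1}.

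For the group $\pi$ we use Chern classes, as in \cite{Ven}. Let $q$ be the order of a Sylow $p$-subgroup of $\pi$, and let $s$ be the $p$-rank of $\pi$. For $1\leq j\leq s$, let $\theta_j\in R(\pi)$ be the Chern class of degree $2(q-q/p^j)$ of the complex regular representation. We claim that $\{\theta_1,\ldots,\theta_s\}$ is sufficient for $\pi$.

By Quillen's theorem \cite{Qui}, every closed point of $\Spec R(\pi)$ comes from a closed point $v$ of $\Spec R(E)$, for some elementary abelian $p$-subgroup $E$, say of rank $u$. The total Chern class of the regular representation of $E$ is the product of $1+c_1(\chi)$ over the characters $\chi$ of $E$. The classes $c_1(\chi)$ form an $\Fp$-vector space of dimension $u$. So the restriction to $E$ of the total Chern class for $\pi$, evaluated at $v$ and written as a polynomial in a variable $T$, has the form
\[
\prod_\chi\big(1+c_1(\chi)(v)\,T\big)^{[\pi:E]}=\Big(1+\sum_{j=1}^uD_jT^{\,p^u-p^{u-j}}\Big)^{[\pi:E]},\qquad D_j\in k .
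\]
If $v$ is not the origin, then some $D_j$ is nonzero; take the least such $j$. The largest power of $p$ dividing $[\pi:E]$ is $q/p^u$. Hence the first nonconstant term of this polynomial occurs in degree $(q/p^u)(p^u-p^{u-j})=q-q/p^j$. So $\theta_j(v)\neq0$, which proves the claim.

Now consider the LHS spectral sequence
\[
E_2^{i,j}=\opH^i(\pi,\opH^j(G^0,M))\Rightarrow\opH^{i+j}(G,M).
\]
By \cite[Theorem 6.1]{Eve}, its $E_2$-page is finite over the algebra generated by the classes $\eta$ and $\theta_j$. All of these come from $\Hbul(G,k)$. By \cite[Lemma 1.6]{FS}, the classes $\eta$ together with the inflations of the $\theta_j$ are sufficient for $G$. Their degrees divide
\[
N=N_0\,|\pi|^2\,q\prod_{j=1}^s(p^j-1).
\]
Since $p^s\leq|\pi|$ and $s\leq\ell$, we have $N\leq2|G^0|\,|\pi|^{3+\ell}\leq|G|^{\ell+4}$. Passing to powers shows that $\opH^N(G,k)_{\ol0}$ is sufficient. The algebra generated by this space has Krull dimension $r(G)$. By Noether normalization over the infinite field $k$, it is finite over a polynomial subalgebra on $r(G)$ elements of the space.
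\end{proof}

\subsection{The degree bounds}\label{subsec:main}

We can now prove the effective finite generation theorem.

\begin{theorem}\label{thm:upper}
Let $G$ be a nontrivial finite group scheme over a field of characteristic $p>0$, or a nontrivial finite supergroup scheme over a field of characteristic $p>2$. Set $\ell=\log_2|G|$ and $r=r(G)$, so that $r\leq\ell$.
\begin{enumerate}
\item The algebra $\Hbul(G,k)$ has a presentation with generators in degrees at most $2^{11\cdot2^r\ell^4}$ and relations in degrees at most $2^{18\cdot4^r\ell^4}$. In particular, $\beta(G)\leq2^{11|G|\ell^4}$.
\item For each $M$, the $\Hbul(G,k)$-module $\Hbul(G,M)$ is generated in degrees at most
\[
\big(2^{11\ell^4}\dim M\big)^{2^r}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed and that $M\neq0$. If $r=0$, then $\Hbul(G,M)$ is finite-dimensional for every $M$. So $k$ has finite projective dimension and is therefore projective, and there is nothing to prove.

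Suppose that $r\geq1$, and apply Theorem \ref{thm:abstract} to the classes of Proposition \ref{prop:parameters}. By that proposition and Corollary \ref{cor:kappa},
\[
\log_2N\leq\ell(\ell+4)\leq5\ell^2,\qquad\log_2\kappa\leq2\ell+5\ell^3\leq7\ell^3,\qquad\log_2(2\kappa^r)\leq8\ell^4 .
\]
The logarithm of the bound in Theorem \ref{thm:abstract}(1) is thus at most
\[
1+5\ell^2+2^r(8\ell^4+\log_2\dim M)\leq2^r(11\ell^4+\log_2\dim M).
\]
This proves (2), as well as the bound for the generators in (1). The logarithm of the bound for the relations in Theorem \ref{thm:abstract}(2) is at most $2+5\ell^2+16\cdot4^r\ell^4\leq18\cdot4^r\ell^4$. Finally, $2^r\leq2^\ell=|G|$.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $k$ be a field of characteristic $p>0$, and set $\gamma=1/(c_2\,p\log_2p)$. Let $B_k(n)$ be the maximum of $\beta(G)$ over all finite $k$-group schemes $G$ with $|G|\leq n$. Then for all $n\geq\max\{2,2^{1/\gamma}\}$,
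\[
2^{n^\gamma/2}\leq B_k(n)\leq2^{11n(\log_2n)^4}.
\]
If $p>2$, the same inequalities hold for the maximum over finite supergroup schemes. Moreover, there are infinitesimal unipotent group schemes $G$ of height one and of arbitrarily large order with $\beta(G)\geq2^{|G|^\gamma}$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:upper}(1). Let $G_m$ be the group scheme with group algebra $V(L)$, where $L$ is the Lie algebra of Theorem \ref{thm:lower}(1) for the integer $m$. Then $|G_m|\leq p^{c_2pm}=2^{m/\gamma}$, and so
\[
\beta(G_m)\geq2^{2^m}\geq2^{|G_m|^\gamma}.
\]
The orders $|G_m|$ are unbounded by Theorem \ref{thm:upper}. Given $n$, take $m=\lfloor\gamma\log_2n\rfloor\geq1$. Then $|G_m|\leq n$ and $2^m\geq n^\gamma/2$, which gives the lower bound.
\end{proof}

\begin{remark}
The exponential dependence on $r$ in Theorem \ref{thm:upper} is necessary. For the group schemes $G_m$ above and for fixed $p$, both $r$ and $\ell$ are $O(m)$, while $\log_2\beta(G_m)\geq2^m$. So in the estimate $\log_2\beta(G)\leq11\cdot2^r\ell^4$, the factor $2^r$ cannot be replaced by a subexponential function of $r$, even at the cost of a higher power of $\ell$.
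\end{remark}

\end{document}
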